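\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\nat}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mean}{\mathfrak{m}}
\newcommand{\lam}{\lambda}
\newcommand{\ol}{\overline}
\newcommand{\di}{\,\mathrm{d}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\begin{document}
\title[Generators in reflexive spaces]{On generators of nonexpansive semigroups in reflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a classical theorem of K\=omura, every continuous semigroup of nonexpansive mappings on a closed convex subset of a Hilbert space is obtained by iterating the resolvents of a monotone operator. Baillon and Reich extended this to Banach spaces under uniform differentiability assumptions on the norm. We prove that this nonlinear Hille--Yosida theorem holds in every reflexive Banach space, with no condition on the norm. The semigroup may act on any nonexpansive retract of a closed convex set, and the exponential formula has an explicit rate which depends only on the modulus of continuity of the orbit. In particular, the infinitesimal generator is densely defined and determines the semigroup. We also show that every nonexpansive retract of a closed convex subset of a reflexive space is a sunny nonexpansive retract. Both results come from a selection theorem which finds a semigroup in a convex set of approximate flows.
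\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Hilbert space and $A$ be a maximal monotone operator on $X.$ The resolvents $J_\lam:=(I+\lam A)^{-1},$ where $\lam>0,$ are nonexpansive. If $A$ is the subdifferential of a convex lower semicontinuous function, they are the proximal mappings of that function. Their iterates converge, and the \emph{exponential formula}
\begin{equation}\label{eq:exp}
 S(t)x=\lim_{n\to\infty}\Big(I+\frac tn A\Big)^{-n}x,\qquad x\in\ol{\dom A},
\end{equation}
defines a continuous semigroup of nonexpansive mappings which solves the equation $u'+Au\ni0.$ K\=omura~\cite{komura} proved the converse: every such semigroup on a closed convex subset of $X$ has the form~\eqref{eq:exp}. See also Crandall and Pazy~\cite{cp} and the book by Brezis~\cite{brezis}. The two statements together are known as the nonlinear Hille--Yosida theorem.

In a Banach space, proximal mappings and resolvents are different objects. Ba\v{c}\'ak and Kohlenbach~\cite{bk} showed that proximal mappings in uniformly convex spaces are uniformly continuous on bounded sets. They made a point of avoiding differentiability of the norm, and one of their motivations was the iteration with steps $t/n$ in~\eqref{eq:exp}. The mappings which remain nonexpansive are the resolvents of accretive operators, and for these Crandall and Liggett~\cite{cl} established~\eqref{eq:exp} in every Banach space. The converse has been studied since then:
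\begin{quote}
Is every continuous semigroup of nonexpansive mappings on a closed convex subset of $X$ generated, through~\eqref{eq:exp}, by an accretive operator?
\end{quote}
Crandall and Liggett~\cite{cl2} gave a positive answer in finite dimensions, and Baillon~\cite{baillon} in uniformly smooth spaces. An account of the problem is given by Ha and Jung~\cite{hj}. The most general published result known to us is the following one from~\cite{reich-pf,reich-hy}.

\begin{thm}[Reich]\label{thm:reich}
Let $X$ be a reflexive Banach space with a uniformly G\^ateaux differentiable norm, and let $S$ be a continuous semigroup of nonexpansive mappings on a closed convex set $C\subset X.$ Then there is an accretive operator $A$ with $\ol{\dom A}=C\subset\ran(I+\lam A),$ for every $\lam>0,$ such that~\eqref{eq:exp} holds.
\end{thm}

We prove that reflexivity alone suffices (Theorem~\ref{thm:main}). Neither smoothness nor strict convexity of the norm is assumed, and the space need not admit a uniformly convex renorming. The result applies, for instance, to every equivalent norm on Tsirelson's space or on $\big(\bigoplus_n\ell_\infty^n\big)_{\ell_2}.$ The set $C$ may be any nonexpansive retract of a closed convex set, so it need not be convex. If $C$ is a nonexpansive retract of $X,$ the generator can be chosen $m$-accretive. K\=omura's differentiability theorem follows in every reflexive space: the infinitesimal generator of $S$ is densely defined, and it determines $S$ (Corollary~\ref{cor:komura}).

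Our second result concerns the counterpart of the simplest proximal mapping, the metric projection. A retraction $Q$ of a convex set $D$ onto a subset $C$ is \emph{sunny} if
\begin{equation*}
 Q\big(Qx+s(x-Qx)\big)=Qx
\end{equation*}
whenever $x\in D,$ $s\ge0$ and $Qx+s(x-Qx)\in D.$ Sunny nonexpansive retractions take over the role of metric projections outside Hilbert spaces; see \cite{gr,ks}. Bruck~\cite{bruck-proj} proved that in uniformly smooth spaces every nonexpansive retract is the range of a sunny nonexpansive retraction, and Reich~\cite{reich-res} obtained this retraction as a limit of resolvents. We show that Bruck's theorem holds in every reflexive space (Theorem~\ref{thm:sunny}).

Some negative results explain why a new method is needed. The classical proofs construct $J_\lam$ as the limit of
\begin{equation*}
 \Big(I+\frac\lam h\big(I-S(h)\big)\Big)^{-1}
\end{equation*}
as $h\to0.$ Without smoothness this limit can fail to exist already in dimension three~\cite{cl2}, and different $m$-accretive operators can generate the same semigroup~\cite{cl}. A generator therefore has to be selected. In infinite dimensions one can pass to weak limits, but these do not respect compositions of nonlinear mappings.

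We obtain $J_\lam x$ as the rest point of the flow of $u'+Au\ni(x-u)/\lam.$ Approximations to this flow can be written in terms of $S$ alone, and their relevant properties define a weakly compact convex set. The main step, Theorem~\ref{thm:selection}, says that such a set contains an exact semigroup. Otherwise two approximate trajectories drift apart at a positive rate. We refine them alternately and at random, in such a way that the expected rate survives on arbitrarily small time scales. A single linear functional then stays bounded away from zero on a bounded sequence of approximate martingale differences, which reflexivity forbids.

Several ingredients are classical. Minimal invariant convex sets are a standard tool in fixed point theory, as in Kirk's theorem~\cite{kirk}. The use of weakly compact convex sets of nonexpansive mappings is due to Bruck~\cite{bruck-fix}. The estimates leading from the resolvents to~\eqref{eq:exp} are of the kind introduced in~\cite{cl}.

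A related recent development is the preprint~\cite{openai}, according to which every nonexpansive self-mapping of a nonempty bounded closed convex subset of a reflexive space has a fixed point. Our proofs do not use that result. We combine it with ours only in Remark~\ref{rem:fix}.

\section{Preliminaries on accretive operators and invariant means}\label{sec:pre}

All Banach spaces are real, and $\nat:=\{1,2,\dots\}.$ A \emph{semigroup} on a nonempty set $C\subset X$ is a family of nonexpansive mappings $S(t)\colon C\to C,$ $t\ge0,$ such that $S(0)$ is the identity, $S(s+t)=S(s)S(t),$ and every orbit $t\mapsto S(t)x$ is continuous. We put
\begin{equation*}
 \omega_x(t):=\max_{0\le s\le t}\|S(s)x-x\|.
\end{equation*}
A set $C\subset D$ is a \emph{nonexpansive retract} of $D$ if some nonexpansive mapping $R\colon D\to C$ fixes every point of $C.$ If $V,W\colon D\to D$ and $W$ is nonexpansive, a telescoping sum gives
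\begin{equation}\label{eq:tele}
 \|V^kv-W^kv\|\le\sum_{l=0}^{k-1}\|Vv_l-Wv_l\|,\qquad\text{where } v_l:=V^lv.
\end{equation}

An operator $A\subset X\times X$ is \emph{accretive} if
\begin{equation*}
 \|y-y'\|\le\|y-y'+\lam(w-w')\|
\end{equation*}
for all $(y,w),(y',w')\in A$ and $\lam>0.$ Its resolvents $J_\lam:=(I+\lam A)^{-1}$ are then single-valued and nonexpansive on $\ran(I+\lam A).$ It is \emph{$m$-accretive} if $\ran(I+\lam A)=X$ for every $\lam>0.$ We say that $A$ \emph{generates} a semigroup $S$ on $C$ if $\ol{\dom A}=C\subset\ran(I+\lam A)$ for every $\lam>0$ and~\eqref{eq:exp} holds.

\begin{thm}[Crandall, Liggett]\label{thm:cl}
Let $A$ be a closed accretive operator such that $\ran(I+\lam A)$ contains the closed convex hull of $\dom A$ for every $\lam>0.$ Let $x\in\dom A.$ If the function $u(t):=S(t)x$ given by~\eqref{eq:exp} is differentiable almost everywhere, then $u'(t)+Au(t)\ni0$ for almost every $t.$
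\end{thm}
\begin{proof}
See \cite[Theorem II]{cl}.
\end{proof}

The multiplicative semigroup $\nat$ is commutative and hence has an invariant mean~\cite{day}. We fix one, that is, a positive linear functional $\mean$ on $\ell_\infty$ with $\mean(1)=1$ and $\mean_j\,\alpha_{pj}=\mean_j\,\alpha_j$ for every $p\in\nat.$ The subscript indicates the variable. The mean $\mean_j\,y_j$ of a bounded sequence in a reflexive space $Y$ is defined by $\langle y^*,\mean_j\,y_j\rangle=\mean_j\langle y^*,y_j\rangle$ for $y^*\in Y^*.$ By invariance it depends only on the terms with $j\in p\nat,$ so it makes sense for sequences defined only on $p\nat.$

\begin{lem}\label{lem:mazur}
Let finitely many bounded sequences in reflexive spaces be given, all defined on $p\nat,$ and let $\eta>0.$ There is a random variable $\xi$ with finitely many values in $p\nat$ such that $\|\E y_\xi-\mean_j\,y_j\|\le\eta$ for each of the given sequences $(y_j).$
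\end{lem}
\begin{proof}
After passing to a product space we may assume that there is only one sequence. By the separation theorem, its mean lies in the closed convex hull of $\{y_j\colon j\in p\nat\}.$
\end{proof}

If $Y$ is reflexive and $\Omega$ is a probability space, the Bochner space $L_2(\Omega;Y)$ is reflexive and its dual is $L_2(\Omega;Y^*)$; see \cite[Section IV.1]{du}.

\begin{lem}\label{lem:weak}
Let $Y$ be reflexive and let $\F_0\subset\F_1\subset\cdots$ be $\sigma$-algebras which generate the $\sigma$-algebra of $\Omega.$ If $(d_k)$ is bounded in $L_2(\Omega;Y)$ and $\E(d_k\mid\F_{k-1})\to0$ in norm, then $d_k\to0$ weakly.
\end{lem}
\begin{proof}
If $g\in L_2(\Omega;Y^*)$ is $\F_m$-measurable and $k>m,$ then $\E\langle g,d_k\rangle=\E\langle g,\E(d_k\mid\F_{k-1})\rangle,$ which tends to $0.$ Such functions $g,$ with $m$ arbitrary, are dense in $L_2(\Omega;Y^*).$
\end{proof}

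\section{Results}

From now on $X$ is a reflexive Banach space, $D\subset X$ is a nonempty closed convex set, $R\colon D\to C$ is a nonexpansive retraction onto a set $C\subset D,$ and $S$ is a semigroup on $C.$ The classical problem is the case $C=D.$ We write $S(t)$ also for the mapping $S(t)R$ on $D.$ These extended mappings are nonexpansive, satisfy the semigroup law and have continuous orbits, but $S(0)=R.$

Let $H:=\{1/n\colon n\in\nat\}$ and let $\I$ be a nonempty index set. A \emph{scheme} is a family $T=(T^i_t)_{i\in\I,\,t\in H}$ of nonexpansive mappings $D\to D.$ We regard schemes as points of $X^{\I\times H\times D}.$ On this space, the product of the norm topologies is called the \emph{strong} topology, and the product of the weak topologies the \emph{weak} one. They have the same continuous linear functionals, and hence the same closed convex sets. For $k\in\nat$ define
\begin{equation*}
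 (\Psi_kT)^i_t:=\big(T^i_{t/k}\big)^k.
\end{equation*}
Then $\Psi_k\Psi_m=\Psi_{km},$ and~\eqref{eq:tele} shows that each $\Psi_k$ is strongly continuous on the set of schemes. It need not be weakly continuous.

A set $\K$ of schemes is \emph{admissible} if it is nonempty, closed, convex and invariant under every $\Psi_k,$ and if for each $i\in\I$ and $z\in D$ there are a set $B\subset D$ containing $z$ and a constant $M>0$ such that
\begin{equation}\label{eq:adm}
 T^i_tv\in B\quad\text{and}\quad\|T^i_tv-S(t)v\|\le Mt,\qquad\text{for all } T\in\K,\ t\in H,\ v\in B.
\end{equation}
Our first goal is to find in every admissible set a common fixed point of the mappings~$\Psi_k.$ For a scheme $T,$ let $\Z(T)$ be the smallest convex set which contains $T$ and is invariant under every $\Psi_k.$

\begin{lem}\label{lem:minimal}
Every admissible set contains a minimal admissible set. If $\K$ is a minimal admissible set and $T\in\K,$ then $\Z(T)$ is strongly dense in $\K.$
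\end{lem}
\begin{proof}
By~\eqref{eq:adm}, each coordinate is bounded on an admissible set. Such a set is therefore weakly compact by Tychonoff's theorem, and Zorn's lemma gives the first claim. The strong closure of $\Z(T)$ is a closed convex subset of $\K,$ and it is invariant because each $\Psi_k$ is strongly continuous. Thus it is admissible and equals $\K.$
\end{proof}

For the next two lemmas we fix an admissible set $\K,$ a scheme $G\in\K,$ an index $i,$ and $B,M$ as in~\eqref{eq:adm}. The index $i$ is omitted from the notation. The coordinatewise mean
\begin{equation*}
 \ol G:=\mean_k\,\Psi_kG
\end{equation*}
belongs to $\K$ by the separation theorem. For $j\in\nat$ and a positive multiple $t$ of $1/j,$ put $U_j(t):=(G_{1/j})^{jt}.$ If $n$ divides $j,$ then $U_j(1/n)=(\Psi_{j/n}G)_{1/n}.$ The invariance of the mean gives
\begin{equation}\label{eq:mean}
 \ol G_{1/n}v=\mean_j\,U_j(1/n)v,\qquad v\in D,\ n\in\nat.
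\end{equation}

A \emph{string} of length $|a|=n$ is a sequence $a=(a(0),\dots,a(n-1))$ of points of $B.$ Its \emph{path} $\pi a\colon[0,1)\to X$ is given by
\begin{equation*}
 \pi a(\tau):=S\Big(\tau-\frac ln\Big)a(l),\qquad \frac ln\le\tau<\frac{l+1}n.
\end{equation*}
Let $n'=nk$ and $V=T_{1/n'}$ for some $T\in\K.$ The \emph{refinement} of $a$ by $V$ is the string $a'$ of length $n'$ with
\begin{equation*}
 a'(lk+r):=V^ra(l),\qquad 0\le l<n,\quad 0\le r<k.
\end{equation*}
A string obtained from $a$ by finitely many refinements is a \emph{descendant} of $a.$ For every descendant $a'$ we have
\begin{equation}\label{eq:paths}
 \sup_\tau\|\pi a'(\tau)-\pi a(\tau)\|\le M\Big(\frac1{|a|}-\frac1{|a'|}\Big).
\end{equation}
Indeed, \eqref{eq:tele} and~\eqref{eq:adm} give $\|V^ra(l)-S(r/n')a(l)\|\le Mr/n'$ for $r\ge1.$ This proves~\eqref{eq:paths} for one refinement, and the bounds add up.

If $|a|$ divides $n'$ and $n'$ divides $j,$ we write $a[j,n']$ for the refinement of $a$ by $U_j(1/n').$ Note that $a[j,n'][j,n'']=a[j,n'']$ whenever the left-hand side is defined.

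For strings $a,b$ of the same length $n$ and mappings $V,W\colon D\to D,$ we define the \emph{gain}
\begin{equation*}
 \Gamma(a,V;b,W):=\sum_{l=0}^{n-1}\Big(\|Va(l)-Wb(l)\|-\|a(l)-b(l)\|\Big).
\end{equation*}
When a scheme or one of the families $U_j$ stands in place of $V$ or $W,$ it is evaluated at $t=1/n.$ The gain is symmetric in the pairs $(a,V)$ and $(b,W),$ and it is convex in $W.$ If $a',b'$ are the refinements of length $nk$ of $a,b$ by $V,W,$ respectively, then the sums telescope and
\begin{equation}\label{eq:gain}
 \Gamma(a,V^k;b,W^k)=\Gamma(a',V;b',W).
\end{equation}

The first lemma allows us to return to the scheme $\ol G$ without losing gain on average.

\begin{lem}\label{lem:unfold}
Let $Z\in\Z(\ol G)$ and let $b$ be a string. There is a random descendant $b'$ of $b,$ with finitely many values, such that
\begin{equation*}
 \Gamma(a,U_j;b,Z)\le\E\,\Gamma\big(a[j,|b'|],U_j;b',\ol G\big)
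\end{equation*}
for every string $a$ of length $|b|$ and every $j$ divisible by all values of $|b'|.$
\end{lem}
\begin{proof}
Consider the set of those $Z\in\K$ for which the conclusion holds for every string~$b.$ It contains $\ol G,$ since we may take $b'=b.$ It is convex, since $\Gamma$ is convex in $Z$ and we may mix the corresponding random descendants with the same weights.

Suppose that it contains $Z.$ Given $k\in\nat$ and a string $b$ of length $n,$ let $b^\sharp$ be the refinement of $b$ by $Z_{1/(nk)}.$ If $nk$ divides $j,$ then~\eqref{eq:gain} gives
\begin{equation*}
 \Gamma(a,U_j;b,\Psi_kZ)=\Gamma\big(a[j,nk],U_j;b^\sharp,Z\big).
\end{equation*}
Hence the random descendant associated with $Z$ and $b^\sharp$ works for $\Psi_kZ$ and $b.$ The set is thus invariant under every $\Psi_k,$ and it contains $\Z(\ol G).$
\end{proof}

The second lemma turns a positive gain into a direction in which the distance of two paths decreases. Let $Y:=L_2(0,1;X),$ and write $\|y\|_1:=\int_0^1\|y(\tau)\|\di\tau$ for $y\in Y.$ Fix an integer $N\ge2.$ For a string $a$ of length $n$ and a multiple $j$ of $Nn,$ define $\Lambda(a,j)\in Y$ by
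\begin{equation*}
 \Lambda(a,j):=n\,\mathbf 1_{E_n}\cdot\big(\pi(a[j,Nn])-\pi a\big),\qquad E_n:=\bigcup_{l=1}^{n}\Big[\frac ln-\frac1{Nn},\frac ln\Big).
\end{equation*}
By~\eqref{eq:paths} we have $\|\Lambda(a,j)\|_Y\le M.$ We put $\ol\Lambda(a):=\mean_j\,\Lambda(a,j).$

\begin{lem}\label{lem:test}
Let $a,b$ be strings of length $n,$ let $j,j'$ be multiples of $Nn,$ and put $h:=1/(Nn).$ Assume that $u,v\in Y$ satisfy
\begin{equation*}
 \|u(\tau)-\pi(a[j',Nn])(\tau)\|\le Mh\quad\text{and}\quad\|v(\tau)-\pi(b[j,Nn])(\tau)\|\le Mh
\end{equation*}
for every $\tau.$ Then $d:=\Lambda(a,j')-\Lambda(a,j)$ satisfies
\begin{equation*}
 \|u-v\|_1-\|u-v-sd\|_1\ge\frac sN\Big(\Gamma(a,U_{j'};b,U_j)-\frac{6M}N\Big),\qquad 0<s\le\frac1n.
\end{equation*}
\end{lem}
\begin{proof}
The left-hand side is concave in $s$ and vanishes at $s=0,$ so it suffices to consider $s=1/n.$ Put $t:=1/n-h.$ A point of $E_n$ has the form $\tau=l/n+t+\theta$ with $0\le l<n$ and $0\le\theta<h.$ Denote
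\begin{equation*}
 p':=U_{j'}(t)a(l),\qquad p:=U_j(t)a(l),\qquad q:=U_j(t)b(l).
\end{equation*}
Then $u(\tau)$ is within $Mh$ of $S(\theta)p',$ the point $v(\tau)$ is within $Mh$ of $S(\theta)q,$ and $d(\tau)/n=S(\theta)p'-S(\theta)p.$ Since $S(\theta)U_j(t)$ is nonexpansive,
\begin{equation*}
 \Big\|u(\tau)-v(\tau)-\frac{d(\tau)}n\Big\|\le\|S(\theta)p-S(\theta)q\|+2Mh\le\|a(l)-b(l)\|+2Mh.
\end{equation*}
On the other hand, the nonexpansiveness of $S(h-\theta)$ and~\eqref{eq:adm} give
\begin{align*}
 \|u(\tau)-v(\tau)\|&\ge\|S(h)p'-S(h)q\|-2Mh\\
 &\ge\|U_{j'}(1/n)a(l)-U_j(1/n)b(l)\|-4Mh.
\end{align*}
We subtract these estimates and integrate over $E_n.$ As $d$ vanishes outside $E_n,$ we obtain
\begin{equation*}
 \|u-v\|_1-\Big\|u-v-\frac dn\Big\|_1\ge h\big(\Gamma(a,U_{j'};b,U_j)-6Mhn\big),
\end{equation*}
which is the claim for $s=1/n.$
\end{proof}

These lemmas yield the selection theorem.

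\begin{thm}\label{thm:selection}
Every admissible set contains a scheme $T$ such that $\Psi_kT=T$ for all $k\in\nat.$
\end{thm}
\begin{proof}
By Lemma~\ref{lem:minimal} we may assume that the admissible set $\K$ is minimal. Choose $G\in\K$ and define $\ol G$ as above. We show that $\Psi_NG\to\ol G$ strongly as $N\to\infty.$ This suffices, because then $\Psi_k\ol G=\lim_N\Psi_{kN}G=\ol G.$

Assume the contrary. Then there are $i\in\I,$ $n_0\in\nat,$ $z\in D$ and $\delta>0$ such that
\begin{equation}\label{eq:start}
 n_0\big\|(\Psi_NG)^i_{1/n_0}z-\ol G{}^i_{1/n_0}z\big\|\ge3\delta
\end{equation}
for infinitely many $N.$ Choose $B\ni z$ and $M$ as in~\eqref{eq:adm}, and fix $N\ge2$ which satisfies~\eqref{eq:start} and $6M/N\le\delta.$ We use the notation introduced above with these data, and we put $\eta_k:=2^{-k-2}\delta$ for $k\ge0.$

\emph{Step 1: Alternating refinement.} We construct random triples $(a_k,b_k,j_k),$ for $k\ge0,$ each with finitely many values. Here $a_k$ and $b_k$ are strings of a common length~$n_k,$ and $j_k$ is a multiple of $Nn_k.$ Let $a_0=b_0$ be the string of length $n_0$ with all entries equal to $z,$ and let $j_0:=Nn_0.$

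Assume that the triples up to the index $k$ have been drawn. Write $(a,b,j)$ for the last one and $n:=n_k,$ and let $\E_k$ denote the expectation conditional on this history. Put $h:=1/(Nn)$ and $b^\sharp:=b[j,Nn].$ Since $U_j(h)=(\Psi_{jh}G)_h,$ Lemma~\ref{lem:minimal} provides $Z\in\Z(\ol G)$ with
\begin{equation}\label{eq:c1}
 \sum_{l=0}^{Nn-1}\|Z_hb^\sharp(l)-U_j(h)b^\sharp(l)\|\le\eta_k.
\end{equation}
Let $a_{k+1}$ be the random descendant of $b^\sharp$ which Lemma~\ref{lem:unfold} associates with $Z,$ and let $n_{k+1}$ be its length. By~\eqref{eq:mean} and Lemma~\ref{lem:mazur}, there is a random integer $j_{k+1}$ with finitely many values, each divisible by all values of $Nn_{k+1},$ such that
\begin{gather}
 \sum_{l=0}^{n-1}\big\|\E_kU_{j_{k+1}}(1/n)a(l)-\ol G_{1/n}a(l)\big\|\le\eta_k,\label{eq:c2}\\
 \big\|\E_k\Lambda(c,j_{k+1})-\ol\Lambda(c)\big\|_Y\le\eta_k.\label{eq:c3}
\end{gather}
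In~\eqref{eq:c3} the string $c$ ranges over the finite set which consists of $a$ and all possible values of $a_{k+1}.$ We draw $a_{k+1}$ and $j_{k+1}$ independently, given the history, and set
\begin{equation*}
 b_{k+1}:=a[j_{k+1},n_{k+1}].
\end{equation*}
Thus the two strings exchange their roles at each stage. Let $\Omega$ be the probability space of all infinite histories, and let $\F_k$ be generated by the triples up to the index~$k.$

\emph{Step 2: The expected gain persists.} Put
\begin{equation*}
 \gamma_k:=\Gamma(a_k,\ol G;b_k,U_{j_k}),\qquad\gamma_k':=\Gamma(a_k,U_{j_{k+1}};b_k,U_{j_k}).
\end{equation*}
We have $\gamma_0\ge3\delta$ by~\eqref{eq:start}. Jensen's inequality and~\eqref{eq:c2} give $\E_k\gamma_k'\ge\gamma_k-\eta_k.$ In the notation of Step~1, it follows from~\eqref{eq:gain} and~\eqref{eq:c1} that
\begin{equation*}
 \gamma_k'\le\Gamma\big(a[j_{k+1},Nn],U_{j_{k+1}};b^\sharp,Z\big)+\eta_k.
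\end{equation*}
Apply Lemma~\ref{lem:unfold} for each value of $j_{k+1}.$ By independence,
\begin{equation*}
 \E_k\gamma_k'\le\E_k\Gamma\big(b_{k+1},U_{j_{k+1}};a_{k+1},\ol G\big)+\eta_k=\E_k\gamma_{k+1}+\eta_k.
\end{equation*}
Since $2\sum_k\eta_k=\delta,$ we conclude that
\begin{equation}\label{eq:persist}
 \E\gamma_k'\ge2\delta,\qquad k\ge0.
\end{equation}

\emph{Step 3: A weakly null sequence.} For $k\ge1$ let
\begin{align*}
 d_k&:=\Lambda(a_k,j_{k+1})-\Lambda(a_k,j_k)\\
 &\phantom{:}=\big(\Lambda(a_k,j_{k+1})-\ol\Lambda(a_k)\big)-\big(\Lambda(a_k,j_k)-\ol\Lambda(a_k)\big).
\end{align*}
Then $\|d_k\|_Y\le2M.$ By~\eqref{eq:c3} with $c=a_k,$ the expectation of the first bracket given $\F_k$ has norm at most $\eta_k.$ The expectation of the second bracket given $\F_{k-1}$ has norm at most $\eta_{k-1}.$ This follows from~\eqref{eq:c3} at the preceding stage, because $a_k$ and $j_k$ are independent given $\F_{k-1}.$ Hence $\|\E(d_k\mid\F_{k-1})\|_Y\le\eta_k+\eta_{k-1},$ and Lemma~\ref{lem:weak} shows that $d_k\to0$ weakly in $L_2(\Omega;Y).$

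\emph{Step 4: The contradiction.} In each of the sequences
\begin{equation*}
 a_0,b_1,a_2,b_3,\dots\qquad\text{and}\qquad b_0,a_1,b_2,a_3,\dots
\end{equation*}
every string is a descendant of the preceding one, and $n_k\ge N^k.$ By~\eqref{eq:paths}, the corresponding paths converge uniformly on $\Omega\times[0,1).$ Denote the limits by $u$ and $v,$ respectively. They belong to $L_2(\Omega;Y).$ The Hahn--Banach theorem gives a linear functional $g$ on $L_2(\Omega;Y)$ such that
\begin{equation*}
 g(u-v)=\E\|u-v\|_1\qquad\text{and}\qquad|g(y)|\le\E\|y\|_1\quad\text{for every }y.
\end{equation*}
In particular, $g$ is continuous.

Let $k\ge2$ be even. Then $u$ is a limit of paths of descendants of $a_k[j_{k+1},Nn_k],$ and $v$ is a limit of paths of descendants of $b_k[j_k,Nn_k].$ By~\eqref{eq:paths}, Lemma~\ref{lem:test} applies at every point of $\Omega$ with $(a,b,j,j')=(a_k,b_k,j_k,j_{k+1}).$ Let $s>0$ be the smallest value of $1/n_k.$ Taking expectations and using~\eqref{eq:persist}, we get
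\begin{equation*}
 g(d_k)\ge\frac{\E\|u-v\|_1-\E\|u-v-sd_k\|_1}s\ge\frac1N\Big(\E\gamma_k'-\frac{6M}N\Big)\ge\frac\delta N.
\end{equation*}
This holds for every even $k\ge2$ and contradicts Step~3.
\end{proof}

We apply Theorem~\ref{thm:selection} with $\I:=(0,\infty)\times D.$ For $i=(\lam,x)$ put
\begin{equation*}
 F_i(v):=\frac{x-v}\lam.
\end{equation*}
We also use an extra index $0,$ with $F_0:=0$ and with $T^0_t:=S(t)$ for every scheme $T.$ The next proposition provides the flows obtained from $S$ by adding the forces $F_i,$ for all $i$ at once.

\begin{prop}\label{prop:forced}
There is a scheme $T$ with $\Psi_kT=T$ for all $k\in\nat$ which has the following properties for every $i=(\lam,x)\in\I.$
\begin{enumerate}
 \item\label{i:contr} The mapping $T^i_t$ is $e^{-t/\lam}$-Lipschitz for every $t\in H.$
 \item\label{i:compare} For every $i'\in\I\cup\{0\}$ and every bounded set $B\subset D$ there is $c\ge0$ such that
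 \begin{equation}\label{eq:compare}
  \|T^i_tv-T^{i'}_tv\|\le\int_0^t\big\|(F_i-F_{i'})(S(s)v)\big\|\di s+ct^2,\qquad v\in B,\ t\in H.
 \end{equation}
 \item\label{i:scale} If $S(t)=R$ for all $t\ge0,$ then $T^{(k\lam,x)}_t=T^{(\lam,x)}_{t/k}$ for all $k\in\nat$ and $t\in H.$
\end{enumerate}
\end{prop}
\begin{proof}
Fix $z\in C.$ For $i=(\lam,x)$ put $\kappa:=\max_{0\le\tau\le2}\|S(\tau)z-x\|,$ and let $\B_i$ consist of the nonempty sets of the form
\begin{equation*}
 B=\big\{v\in D\colon\|v-S(\tau)z\|\le\rho-2\kappa\tau\text{ for all }\tau\in[0,2]\big\},\qquad\rho\ge(5+2\lam)\kappa.
\end{equation*}
They are bounded, closed and convex, and every bounded subset of $D$ lies in one of them. Let $L_i:=1/\lam$ and $L_0:=0,$ so that each $F_{i'}$ is $L_{i'}$-Lipschitz. For $B\in\B_i$ and $i'\in\I\cup\{0\}$ put
\begin{align*}
 M_{i'}(B)&:=\sup\big\{\|F_{i'}(S(s)v)\|\colon v\in B,\ 0\le s\le1\big\},\\
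 c_{ii'}(B)&:=(L_i+L_{i'})\big(M_i(B)+M_{i'}(B)\big).
\end{align*}
These numbers are finite. Let $\K$ be the set of schemes which satisfy~\eqref{i:contr}, \eqref{i:scale} and, for all $i\in\I$ and $B\in\B_i,$ the following conditions:
\begin{itemize}
 \item[(a)] $T^i_tv\in B$ and $\|T^i_tv-S(t)v\|\le M_i(B)t$ for $v\in B$ and $t\in H$;
 \item[(b)] inequality~\eqref{eq:compare} holds with $c=c_{ii'}(B)$ for every $i'\in\I\cup\{0\}.$
\end{itemize}
All these conditions are closed and convex, and (a) implies~\eqref{eq:adm}. In view of Theorem~\ref{thm:selection}, it remains to show that $\K$ is nonempty and invariant under every $\Psi_k.$

For $i=(\lam,x)$ let $P_i(t)v:=x+e^{-t/\lam}(v-x),$ and let $P_0(t)$ be the identity. Define
\begin{equation*}
 G^i_tv:=\frac1t\int_0^tS(t-s)P_i(t)S(s)v\di s,\qquad v\in D.
\end{equation*}
For the index $0$ this formula gives $S(t)v.$ The scheme $G$ satisfies~\eqref{i:contr}. It also satisfies~\eqref{i:scale}, since $P_i(t)$ depends only on $x$ and $t/\lam.$ We have $P_i(t)v=v+\lam(1-e^{-t/\lam})F_i(v)$ and $0\le t-\lam(1-e^{-t/\lam})\le L_it^2.$ For $v\in B\in\B_i,$ $0\le s\le t$ and $q:=S(s)v,$ it follows that
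\begin{gather*}
 \|P_i(t)q-q\|\le M_i(B)t,\\
 \|P_i(t)q-P_{i'}(t)q\|\le t\|(F_i-F_{i'})(q)\|+c_{ii'}(B)t^2.
\end{gather*}
This gives (b) and the inequality in (a). To see that $G^i_tv\in B,$ it suffices to show that $v':=S(t-s)P_i(t)S(s)v$ lies in $B.$ For $\tau\in[t,2]$ we have
\begin{align*}
 \|v'-S(\tau)z\|&\le\|P_i(t)S(s)v-S(s)S(\tau-t)z\|\\
 &\le e^{-t/\lam}\big(\rho-2\kappa(\tau-t)\big)+(1-e^{-t/\lam})\kappa\le\rho-2\kappa\tau.
\end{align*}
The last inequality uses $te^{-t/\lam}\le\lam(1-e^{-t/\lam})$ and $\rho\ge(5+2\lam)\kappa.$ For $\tau<t\le1,$ the case $\tau=2$ gives
\begin{equation*}
 \|v'-S(\tau)z\|\le\|v'-S(2)z\|+2\kappa\le\rho-2\kappa\le\rho-2\kappa\tau.
\end{equation*}
Hence $G\in\K.$

Now let $T\in\K$ and $k\in\nat.$ Properties~\eqref{i:contr} and~\eqref{i:scale} pass directly to $\Psi_kT,$ and so does~(a) by~\eqref{eq:tele}. To prove (b), let $v\in B\in\B_i,$ and put $h:=t/k,$ $v_l:=(T^i_h)^lv$ and $c:=c_{ii'}(B).$ Then $v_l\in B$ and $\|S(s)v_l-S(s+lh)v\|\le M_i(B)lh$ for $s\ge0.$ By~\eqref{eq:tele},
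\begin{align*}
 \big\|(T^i_h)^kv-(T^{i'}_h)^kv\big\|&\le\sum_{l=0}^{k-1}\Big(\int_0^h\big\|(F_i-F_{i'})(S(s)v_l)\big\|\di s+ch^2\Big)\\
 &\le\int_0^t\big\|(F_i-F_{i'})(S(s)v)\big\|\di s+ch^2\sum_{l=0}^{k-1}(l+1).
\end{align*}
The last term is at most $ch^2k^2=ct^2,$ and so $\Psi_kT\in\K.$
\end{proof}

The following theorem is our main result. With $C=D,$ it removes the differentiability assumption from Theorem~\ref{thm:reich}.

\begin{thm}\label{thm:main}
Let $X$ be a reflexive Banach space, $D\subset X$ a nonempty closed convex set, $C$ a nonexpansive retract of $D,$ and $S$ a semigroup on $C.$ Then $S$ is generated by a closed accretive operator $A$ such that $D\subset\ran(I+\lam A)$ for every $\lam>0.$ Moreover,
\begin{equation}\label{eq:rate}
 \Big\|\Big(I+\frac tnA\Big)^{-n}x-S(t)x\Big\|\le12\,\omega_x\Big(\frac t{\sqrt n}\Big)
\end{equation}
for all $x\in C,$ $t>0$ and $n\in\nat.$
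\end{thm}
\begin{proof}
Let $T$ be the scheme from Proposition~\ref{prop:forced}. For $i=(\lam,x),$ each $T^i_t$ is a strict contraction of $D.$ Since $T^i_1=(T^i_{1/k})^k,$ all these contractions have the same fixed point, which we denote by $J_\lam x.$ Apply~\eqref{eq:compare} with $i'=0$ and $v=J_\lam x,$ and let $t\to0.$ This gives $J_\lam x=RJ_\lam x\in C.$ Define
\begin{equation*}
 A_0:=\Big\{\Big(J_\lam x,\frac{x-J_\lam x}\lam\Big)\colon\lam>0,\ x\in D\Big\},
\end{equation*}
and let $A$ be the closure of $A_0$ in $X\times X.$

We first prove accretivity. Let $(y,w)\in A_0$ come from the index $i,$ so that $F_i(y)=w.$ Let $i'=(\mu,x')\in\I.$ Then
\begin{equation*}
 \|y-J_\mu x'\|\le\|T^i_ty-T^{i'}_ty\|+e^{-t/\mu}\|y-J_\mu x'\|.
\end{equation*}
Move the last term to the left, divide by $t$ and let $t\to0.$ By~\eqref{eq:compare} we get $\|y-J_\mu x'\|\le\mu\|w-F_{i'}(y)\|,$ that is,
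\begin{equation}\label{eq:key}
 \|y-J_\mu x'\|\le\|y+\mu w-x'\|,\qquad(y,w)\in A_0,\ x'\in D,\ \mu>0.
\end{equation}
Now let $(y',w')\in A_0.$ For small $\mu>0,$ the point $x':=y'+\mu w'$ lies in $D$ by convexity. Inequality~\eqref{eq:key} for the pair $(y',w')$ shows that $J_\mu x'=y'.$ For the pair $(y,w)$ it then reads
\begin{equation*}
 \|y-y'\|\le\|y-y'+\mu(w-w')\|.
\end{equation*}
The right-hand side is convex in $\mu,$ so this holds for every $\mu>0.$ Thus $A_0$ and $A$ are accretive, $D\subset\ran(I+\lam A),$ and $J_\lam=(I+\lam A)^{-1}$ on $D.$

Next we compare the resolvents with the orbits. Let $x\in D,$ $z\in C$ and $\lam>0,$ and put $\varphi(\tau):=\|J_\lam x-S(\tau)z\|.$ Proposition~\ref{prop:forced}, with $i'=0$ and $v=S(\tau)z,$ gives
\begin{equation*}
 \varphi(\tau+t)\le e^{-t/\lam}\varphi(\tau)+\frac1\lam\int_\tau^{\tau+t}\|x-S(s)z\|\di s+ct^2,\qquad t\in H,
\end{equation*}
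with one constant $c$ for all $\tau$ in a bounded interval. Iterating this inequality and letting $t\to0,$ we obtain
\begin{equation}\label{eq:integral}
 \|J_\lam x-S(\tau)z\|\le e^{-\tau/\lam}\|J_\lam x-z\|+\frac1\lam\int_0^\tau e^{-(\tau-s)/\lam}\|x-S(s)z\|\di s.
\end{equation}
For $x=z\in C$ and $\tau=\lam$ it follows that $(1-e^{-1})\|J_\lam x-x\|\le2\omega_x(\lam),$ and hence
\begin{equation}\label{eq:dense}
 \|J_\lam x-x\|\le4\omega_x(\lam),\qquad x\in C.
\end{equation}
Since $C$ is closed, we conclude that $\ol{\dom A}=C.$

Let $(y,w)\in A_0.$ By~\eqref{eq:compare} with $i'=0,$ we have $\|S(t)y-y\|\le t\|w\|+o(t)$ as $t\to0$ in $H.$ The function $t\mapsto\|S(t)y-y\|$ is continuous and subadditive, and therefore
\begin{equation}\label{eq:lip}
 \|S(\tau)y-y\|\le\tau\|w\|,\qquad\tau\ge0.
\end{equation}
Also $\|J_\lam y-y\|\le\lam\|w\|$ by~\eqref{eq:key}, so that $\|J_\lam^ny-y\|\le n\lam\|w\|.$ For $n\ge0$ put
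\begin{equation*}
 \alpha_n(\tau):=\|J_\lam^ny-S(\tau)y\|^2,\qquad\beta_n(\tau):=\|w\|^2\big((n\lam-\tau)^2+\lam\tau\big).
\end{equation*}
We have just seen that $\alpha_0\le\beta_0$ and $\alpha_n(0)\le\beta_n(0).$ For $n\ge1,$ inequality~\eqref{eq:integral} and Jensen's inequality yield
\begin{equation*}
 \alpha_n(\tau)\le e^{-\tau/\lam}\alpha_n(0)+\frac1\lam\int_0^\tau e^{-(\tau-s)/\lam}\alpha_{n-1}(s)\di s.
\end{equation*}
The functions $\beta_n$ satisfy the same relation with equality, because $\lam\beta_n'+\beta_n=\beta_{n-1}.$ By induction $\alpha_n\le\beta_n,$ and in particular
\begin{equation*}
 \|J_{t/n}^ny-S(t)y\|\le\frac t{\sqrt n}\|w\|.
\end{equation*}
Finally, given $x\in C,$ take $\mu:=t/\sqrt n,$ $y:=J_\mu x$ and $w:=(x-y)/\mu.$ Then
\begin{equation*}
 \|J_{t/n}^nx-S(t)x\|\le2\|x-y\|+\mu\|w\|=3\|x-y\|,
\end{equation*}
and~\eqref{eq:rate} follows from~\eqref{eq:dense}.
\end{proof}

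\begin{rem}
The choice of $A$ relies on Zorn's lemma and on an invariant mean, and $A$ is not unique in general. The rate~\eqref{eq:rate}, however, is explicit and does not depend on the space. Reflexivity entered only through Theorem~\ref{thm:selection}. There it gave the compactness of admissible sets, the existence of the means, and Lemma~\ref{lem:weak}.
\end{rem}

For convex domains we obtain a characterization of the semigroups which have an $m$-accretive generator.

\begin{cor}\label{cor:macc}
A semigroup on a closed convex subset $C$ of a reflexive Banach space $X$ is generated by an $m$-accretive operator if and only if $C$ is a nonexpansive retract of $X.$ In particular, every semigroup on $X$ is generated by an $m$-accretive operator.
\end{cor}
\begin{proof}
Sufficiency is Theorem~\ref{thm:main} with $D=X.$ Conversely, let $A$ be $m$-accretive with $\ol{\dom A}=C.$ Its resolvents $J_\lam\colon X\to C$ are nonexpansive and converge pointwise on $C$ to the identity as $\lam\to0.$ Hence the sequence $(J_{1/n})$ is pointwise bounded on $X,$ and it has a cluster point in the topology of pointwise weak convergence. This cluster point is a nonexpansive retraction onto $C.$
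\end{proof}

The \emph{infinitesimal generator} of $S$ is the operator $Lx:=\lim_{t\downarrow0}(S(t)x-x)/t,$ defined at those $x\in C$ at which the limit exists in norm. In a nonreflexive space its domain can be empty~\cite{cl}. In reflexive spaces we get the full analogue of the Hilbert space result in~\cite{komura}.

\begin{cor}\label{cor:komura}
Let $S$ and $A$ be as in Theorem~\ref{thm:main}. For every $y\in\dom A,$ the orbit $u(t):=S(t)y$ is Lipschitz and satisfies $u'(t)+Au(t)\ni0$ almost everywhere. The infinitesimal generator of $S$ is densely defined in $C,$ and no other semigroup on $C$ has the same infinitesimal generator.
\end{cor}
\begin{proof}
Inequality~\eqref{eq:lip} extends from $A_0$ to $A,$ so $u$ is Lipschitz. Lipschitz curves in a reflexive space are differentiable almost everywhere~\cite{du}, and Theorem~\ref{thm:cl} gives the equation. At every point of differentiability we have $u(t)\in\dom L.$ Therefore $\dom A\subset\ol{\dom L},$ and $\dom L$ is dense in $C.$

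Let $\tilde S$ be a semigroup on $C$ with the same infinitesimal generator, and let $x\in\dom L.$ By subadditivity, the orbits $u(t):=S(t)x$ and $\tilde u(t):=\tilde S(t)x$ are Lipschitz. For almost every $t$ we have $\tilde u(t)\in\dom L,$ and hence $\tilde u(t+h)=S(h)\tilde u(t)+o(h)$ as $h\downarrow0.$ The Lipschitz function $t\mapsto\|u(t)-\tilde u(t)\|$ thus has a nonpositive derivative almost everywhere, so it vanishes. By density, $\tilde S=S.$
\end{proof}

The construction gives information even when all orbits are constant. In that case property~\eqref{i:scale} of Proposition~\ref{prop:forced} extends Bruck's theorem from~\cite{bruck-proj} to all reflexive spaces.

\begin{thm}\label{thm:sunny}
Let $D$ be a nonempty closed convex subset of a reflexive Banach space and let $C$ be a nonexpansive retract of $D.$ Then there is a sunny nonexpansive retraction of $D$ onto $C.$
\end{thm}
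\begin{proof}
Let $S(t)$ be the identity on $C$ for every $t,$ so that $S(t)=R$ on $D.$ Define $J_\lam$ and $A_0$ as in the proof of Theorem~\ref{thm:main}. The mapping $Q:=J_1\colon D\to C$ is nonexpansive, and it fixes every point of $C$ by~\eqref{eq:dense}. Since $T^{(k\lam,x)}_1=T^{(\lam,x)}_{1/k},$ we have $J_{k\lam}=J_\lam$ for all $k\in\nat$ and $\lam>0.$ Hence $J_\lam=Q$ for every rational $\lam>0.$

It follows that $(Qx,r(x-Qx))\in A_0$ for every $x\in D$ and every rational $r>0.$ If $s\ge0$ and $x_s:=Qx+s(x-Qx)$ lies in $D,$ then~\eqref{eq:key} with $\mu=1$ gives
\begin{equation*}
 \|Qx-Qx_s\|\le|r-s|\,\|x-Qx\|.
\end{equation*}
Letting $r\to s,$ we obtain $Qx_s=Qx.$
\end{proof}

\begin{rem}\label{rem:fix}
Let $V\colon D\to D$ be a nonexpansive mapping with a fixed point. Bruck~\cite{bruck-fix} proved that its fixed point set is a nonexpansive retract of $D,$ provided that $V$ has a fixed point in every nonempty bounded closed convex $V$-invariant subset of $D.$ This condition holds if $X$ is reflexive and strictly convex, and Theorem~\ref{thm:sunny} then shows that the fixed point set is the range of a sunny nonexpansive retraction of $D.$ By the main theorem of the preprint~\cite{openai}, the condition, and hence the conclusion, holds in every reflexive space.
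\end{rem}

\end{document}
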